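\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\KK}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\begin{document}

\title[Zilber--Pink for families with a fixed associated graded]{The Zilber--Pink conjecture for one-parameter families of mixed motives with a fixed associated graded}
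\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a family of mixed motives with a fixed associated graded, only the unipotent radical of the motivic Galois group can vary. We determine how it varies when the base is a complex algebraic curve. Outside a finite set, the unipotent radical is either the generic one, or falls short of it by the first homology of $\Gm$ or of an elliptic curve. This proves the Zilber--Pink conjecture for such families, in its form for motivic Galois groups. There is no condition on the associated graded or on the number of weights. We deduce it from a theorem on $p$-adic local systems, which removes the bound on the degree from a finiteness theorem of Cadoret and Tamagawa for unipotent geometric monodromy at a prime of good reduction. The proof uses the variation of the Hodge--Tate decomposition near the Gauss point of the curve.
\end{abstract}
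\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $X$ be a smooth connected complex algebraic curve and $\cM$ a family of mixed motives over $X$. By this we mean a Nori motivic local system (see \cite{IM,Te}). An example is the cohomology of a family of pairs of varieties, restricted to a suitable open subset of the base. For $x\in X(\CC)$, two algebraic groups act on the Betti realization of the fiber $\cM_x$: the Tannakian group $G(\cM)$ of the family, and its subgroup $G(\cM_x)$, the motivic Galois group of the fiber. The latter contains the Mumford--Tate group of $\cM_x$ and is conjectured to be equal to it. The Zariski closure $N$ of the monodromy group is normal in $G(\cM)$, and by \cite{Ja} one has
\[
G(\cM)\ =\ N\cdot G(\cM_x).
\]

We say that $\cM$ has a \emph{fixed associated graded} if the monodromy of $Gr^W\cM$ is trivial. Then $N$ is unipotent, so $G(\cM)$ and $G(\cM_x)$ differ only in their unipotent radicals. Denote the Lie algebras of these radicals by $\fu$ and $\fu_x$. The quotient $\fu/\fu_x$ is a mixed Hodge structure, and
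\[
c(x)\ :=\ \dim_\CC\,(\fu/\fu_x)_\CC/F^0
\]
is the codimension of the period domain of $G(\cM_x)$ in that of $G(\cM)$. A curve should not meet a subvariety of codimension two. Accordingly, the Zilber--Pink conjecture for variations of mixed Hodge structures (\cite{Kl}; we use the strong form of \cite{BKU,BU}) predicts that $c(x)\leq 1$ for all but finitely many $x$.

Eskandari and Murty \cite{EM} consider the space of all mixed Hodge structures with a given associated graded. Under some conditions on the latter, they show that the unipotent radical is as large as possible outside countably many proper subvarieties. Our purpose is to describe, for families that come from geometry, what happens \emph{on} the countable exceptional set. The main result is the following.

\begin{mainthm}\label{thmA}
Let $\cM$ be a family of mixed motives with a fixed associated graded over a smooth connected complex curve $X$. For all but finitely many $x\in X(\CC)$, one of the following holds:
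\begin{itemize}
\item[(i)] $\fu_x=\fu$.
\item[(ii)] There is a nonconstant morphism $f:X\to E$, with $E$ equal to $\Gm$ or an elliptic curve, which induces an isomorphism of Hodge structures $\fu/\fu_x\simeq H_1(E,\QQ)$.
\end{itemize}
In particular, there are only finitely many $x$ with $c(x)\geq 2$.
\end{mainthm}

In (ii) both sides are regarded as quotients of the Malcev Lie algebra of $\pi_1(X,x)$, and $f$ depends on $x$. This alternative cannot be removed. For the family of 1-motives $[\ZZ\to E]$ given by a nonconstant $f$, it occurs whenever $f(x)$ is torsion.

The theorem shows that $W_{-3}\fu\subset\fu_x$ on a Zariski open subset of $X$. As an example, fix $b\in X(\CC)$ and $n\geq1$, and let $\cM_x$ be the motive of the iterated integrals of length $\leq n$ from $b$ to $x$ (see \cite{DG}). Then $N$ is the $n$-step unipotent fundamental group of $X$. For all but finitely many $x$, the group $G(\cM_x)$ contains the whole commutator subgroup of $N$. When $X=\mathbb P^1-\{0,1,\infty\}$, which is the case of multiple polylogarithms, $G(\cM_x)$ has codimension at most one in $G(\cM)$ for all but finitely many $x$.

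We obtain Theorem \ref{thmA} from a statement about Galois representations. Let now $X$ be a smooth geometrically connected curve over a field $K$ of characteristic zero, and $\LL$ a $\QQ_p$-local system on $X$, given by $\rho:\pi_1(X)\to GL(L)$. Let $G$ and $N$ be the Zariski closures of the images of $\pi_1(X)$ and $\pi_1(X_{\ol K})$. For $x\in X(\ol K)$, let $G_x\subset G$ be the Zariski closure of the image of $\Gal(\ol K/K(x))$; it is well defined up to conjugation. Put $N_x=N\cap G_x$. The Lie algebras of $N$, $N_x$, $G_x$ are denoted by $\fn$, $\fn_x$, $\fg_x$.

We say that a curve over a $p$-adic field $k$ has \emph{good reduction} if it is the generic fiber of the complement of finitely many disjoint sections in a smooth projective curve over $\cO_k$. The $\cO_k$-points of this complement are called \emph{integral}.

\begin{mainthm}\label{thmB}
Let $K$ be a number field and $b\in X(K)$. Suppose the following:
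\begin{itemize}
\item[(i)] $N$ is unipotent, and $\LL_b$ is unramified almost everywhere.
\item[(ii)] At every place above $p$, the curve $X$ has good reduction, $b$ is integral, and $\LL_b$ is crystalline.
\end{itemize}
Then for all but finitely many $x\in X(\ol K)$ there is a dominant morphism $f$ from $X_{\ol K}$ to a semiabelian variety $E$ of dimension $\leq 1$ such that
\begin{equation}\label{eq: conclusion}
\rho\bigl(\ker(f_*:\pi_1(X_{\ol K})\to\pi_1(E))\bigr)\ \subset\ G_x(\QQ_p).
\end{equation}
In particular, there are only finitely many $x\in X(\ol K)$ for which $G_x$ has codimension $\geq 3$ in $G$.
\end{mainthm}

For points of \emph{bounded degree}, the last assertion is a theorem of Cadoret and Tamagawa \cite{CT}, valid for all local systems. We shall prove Theorem \ref{thmB} over finitely generated fields (Theorem \ref{thm: fg}).

The degree is controlled by the following local result.

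\begin{mainthm}\label{thmC}
Let $X$ be a curve with good reduction over a finite extension $k$ of $\QQ_p$. Suppose that $N$ is unipotent and that $\LL$ is de Rham at one closed point. Then the points $x\in X(\ol k)$ for which $\fn/\fn_x$ has at least two nonzero Hodge--Tate weights, counted with multiplicity, lie in finitely many closed discs, each of radius $<1$ inside a residue disc.
\end{mainthm}

\subsection{The method of the proofs}

The proof of Theorem \ref{thmB} has three steps.

The first is Kummer theory, in the style of Ribet \cite{Ri}. A proper subgroup of a unipotent group has proper image in the abelianization. Hence, however deep in the weight filtration the degeneration at $x$ may be, it forces a relation of the form $f(x)\in E(K)$, with $f$ a nonconstant map to $\Gm$ or to an abelian variety. All the conjugates of $x$ are then zeros of a single $p$-adic abelian integral.

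The second step bounds the degree of $x$. As in the method of Chabauty and Coleman \cite{Co}, such an integral has a bounded number of zeros in a closed disc. It has infinitely many zeros on $X(\ol k)$, but Theorem \ref{thmC} confines the conjugates of an exceptional point to finitely many closed discs. To prove Theorem \ref{thmC} we use the Sen operator at $x$, that is, the operator defining the Hodge--Tate grading. It belongs to $\fg_x\otimes\CC_p$, but it does not depend continuously on $x$. However, the relative $p$-adic Hodge theory of Scholze \cite{Sc} and Liu--Zhu \cite{LZ} places it on an affine line which does vary continuously on a profinite cover of the Berkovich curve. (This description is familiar from relative Sen theory; see \cite{He}.) We show that the $\QQ_p$-linear relations satisfied by this line are constant near the Gauss point and are invariant under monodromy. A short computation in an exterior square then gives the theorem.

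The third step treats points of bounded degree, following the strategy of \cite{CT}. Infinitely many exceptional points would produce a tower of covers of $X$ of bounded gonality, and we find in this tower groups of automorphisms too large for that to be possible. We include the argument since we need a case of codimension two, which the theorem of \cite{CT} quoted above does not cover.

\subsection{Reinterpretation of Theorem \ref{thmA} in terms of unlikely intersections}

Suppose that $X$ lies in a semiabelian variety $J$ and in no proper algebraic subgroup. Apply Theorem \ref{thmA} to the 1-motives $[\ZZ\to J]$, $1\mapsto x$. If $x$ lies in a subgroup $B$, then $H_1(J/B,\QQ)$ is a quotient of $\fu/\fu_x$. So $X$ meets the union of the subgroups of codimension $\geq2$ in a finite set. Over $\ol\QQ$ this is the theorem of Maurin \cite{Ma} for tori (after Bombieri--Masser--Zannier \cite{BMZ}), of Habegger--Pila \cite{HP} for abelian varieties, and of Barroero--K\"uhne--Schmidt \cite{BKS} in general. We use none of these results.

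For tori and abelian varieties, $p$-adic approaches based on jet spaces and on Coleman's ramification bounds have been developed by Dogra, Pandit and Saha \cite{Do,DP,DS}. A proof of the conjecture for subvarieties of any dimension of an abelian variety over $\ol\QQ$ is given in the preprint \cite{Op}.

These works concern commutative monodromy. By Hain and Zucker \cite{HZ}, the period map of a general family with a fixed associated graded factors through a higher Albanese manifold of $X$. Theorem \ref{thmA} may thus be viewed as the extension of the theorems on curves from semiabelian varieties to these nilmanifolds, which in general are neither groups nor mixed Shimura varieties. For arbitrary families of mixed motives, Terenzi \cite{Te} has shown that the exceptional locus is a countable union of subvarieties.

We should be clear about two limits of the result. The base is a curve. Also, the theorem is about motivic Galois groups. It gives the same statement for Mumford--Tate groups whenever the two are known to agree, as they are for 1-motives \cite{An}. We do not prove the Mumford--Tate version in general.

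\subsection{Organization of the paper}
Section \ref{sec: exceptional} contains the Kummer theory and the definition of the exceptional set. Theorem \ref{thmC} is proved in \S\ref{sec: C}, which can be read independently. Theorems \ref{thmB} and \ref{thmA} are proved in \S\ref{sec: B} and \S\ref{sec: A}.

\section{The exceptional set}\label{sec: exceptional}

\subsection{Setup}\label{sec: setup}

Let $K$ be a finitely generated field of characteristic zero and $K_0$ the algebraic closure of $\QQ$ in $K$. For an embedding $\tau:K\to\ol\QQ_p$, the closure $k_\tau$ of the image is a finite extension of $\QQ_p$. Theorem \ref{thmB} is the case $K=K_0$ of the following statement.

\begin{thm}\label{thm: fg}
Let $\LL$ be a $\QQ_p$-local system on a smooth geometrically connected curve $X$ over $K$, with $N$ unipotent. Let $b\in X(K)$. Suppose that there are a normal finitely generated ring $R$ with fraction field $K$ and a finite set $\cT$ of embeddings $K\to\ol\QQ_p$ such that:
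\begin{itemize}
\item[(i)] $\LL_b$ is unramified at the primes of height one of $R$.
\item[(ii)] Over each $k_\tau$ with $\tau\in\cT$, the curve $X$ has good reduction, $b$ is integral, and $\LL_b$ is crystalline.
\item[(iii)] Every embedding $K_0\to\ol\QQ_p$ is the restriction of an element of $\cT$.
\end{itemize}
Then the conclusion of Theorem \ref{thmB} holds.
\end{thm}

We make some reductions. We may localize $R$. We may replace $K$ by a finite extension, normalizing $R$ and taking all extensions of the elements of $\cT$. We may also add direct summands to $\LL$ as long as the hypotheses are preserved, since Eq. \eqref{eq: conclusion} passes to a summand.

Let $\ol X$ be the smooth completion of $X$ and $A$ its Jacobian. Let $u_1,\dots,u_r$ be a basis of the group $\mathcal U$ of invertible functions $u$ on $X_{\ol K}$ with $u(b)=1$. Set
\[
J\ :=\ A\times\Gm^r,\qquad j=(j_A,u_1,\dots,u_r):X\longrightarrow J,\qquad V\ :=\ V_pJ,
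\]
where $j_A$ is the Abel--Jacobi map based at $b$ and $V_p$ is the rational Tate module. The map $H_1(X_{\ol K},\QQ_p)\to V$ is surjective. We assume that the points of $\ol X-X$ and the endomorphisms of $A$ are defined over $K$, that $1/p\in R$, and that $A$ has good reduction over $R$. Put
\[
\Gamma_0\ :=\ \{\gamma\in R^\times : |\tau(\gamma)|=1\text{ for all }\tau\in\cT\},\qquad \Gamma\ :=\ A(K)\times\Gamma_0^r.
\]
The group $\Gamma\subset J(K)$ is finitely generated and stable under $\End(J)$.

For every finite extension $F$ of $K$, the Kummer map
\begin{equation}\label{eq: kummer}
J(F)\otimes\QQ_p\ \longrightarrow\ H^1(F,V)
\end{equation}
is injective, because $J(F)$ is the sum of a finite group and a free abelian group. The map $j$ defines an extension $\KK$ of $\QQ_p$ by $V$ on $X$, whose fiber at $x$ is the Kummer extension of $j(x)$. \emph{We add to $\LL$ the summand $\KK$ and the Kummer extensions of a finite set of generators of $\Gamma$.} The hypotheses are preserved: $\KK_b$ is split, and the Kummer extensions of $p$-adic units and of points of abelian varieties with good reduction are crystalline \cite[\S3]{BK}. The action on $\KK$ gives a $G$-equivariant surjective homomorphism
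\[
\kappa:N\longrightarrow V,
\]
which induces $j_*$ on $\pi_1(X_{\ol K})$.

We also want $G/N$ to be connected. This can be arranged before $\Gamma$ is defined: adding the Kummer extensions of $\Gamma$ to $\LL\oplus\KK$ only replaces $G/N$ by an extension of it by a unipotent group. So we assume it.

Call a representation of $G/N$ \emph{constant}; it is in particular a representation of $\Gal(\ol K/K)$. By connectedness,
\begin{equation}\label{eq: constants}
G_x/N_x\ =\ G/N\qquad\text{for all }x\in X(\ol K).
\end{equation}
Taking $x=b$, we see that constant representations belong to the Tannakian category generated by $\LL_b$. They are therefore unramified at the primes of height one of $R$ and crystalline at each $\tau\in\cT$.

\subsection{The image of $N_x$ in the Tate module}

\begin{lemma}\label{lem: kummer}
Let $x\in X(\ol K)$.
\begin{itemize}
\item[(a)] There is a semiabelian subvariety $B_x=B'\times B''$ of $A\times\Gm^r$ with $\kappa(N_x)=V_pB_x$.
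\item[(b)] If $B'\neq A$, there is a nonzero $a\in\End(A)$ with $a(j_A(x))\in A(K)$. If $B''\neq\Gm^r$, there is a nonconstant $u\in\mathcal U$ with $u(x)\in\Gamma_0$.
\item[(c)] If $B_x=J$, then $N_x=N$.
\end{itemize}
\end{lemma}

\begin{proof}
By Faltings \cite{FW}, the Galois module $V$ is semisimple and its endomorphism algebra is $\End(J)\otimes\QQ_p$. Let $F$ be a finite Galois extension of $K$ containing $K(x)$. We claim that for $\lambda\in\End(J)\otimes\QQ_p$,
\begin{equation}\label{eq: criterion}
\lambda\kappa(N_x)=0\quad\Longleftrightarrow\quad \lambda j(x)\in\Gamma\otimes\QQ_p\ \text{ in }J(F)\otimes\QQ_p.
\end{equation}
The left side says that $N_x$ acts trivially on the pushforward $\lambda_*\KK_x$. If the right side holds, this extension is isomorphic over $F$ to a constant one, by our choice of summands. The left side follows, since $N_x$ is connected.

Conversely, suppose that $N_x$ acts trivially. By Eq. \eqref{eq: constants}, $\lambda_*\KK_x$ is the restriction of a constant extension, with class $c\in H^1(K,V)$. By the injectivity of Eq. \eqref{eq: kummer}, $\lambda j(x)$ is Galois invariant, so it lies in $J(K)\otimes\QQ_p$, and its Kummer class is $c$. Its components in $K^\times\otimes\QQ_p$ thus have Kummer classes which are unramified at the primes of height one of $R$ and crystalline at $\cT$. Their valuations at all these places vanish (see \cite[Example 3.9]{BK} for the crystalline case). So they lie in $\Gamma_0\otimes\QQ_p$, which proves the claim.

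The $a\in\End(J)\otimes\QQ$ with $aj(x)\in\Gamma\otimes\QQ$ form a left ideal $I$. The solutions of the right side of Eq. \eqref{eq: criterion} form $I\otimes\QQ_p$, as kernels commute with extension of scalars. The algebra $\End(J)\otimes\QQ$ is semisimple, so $I$ is generated by one element
\[
(a',a'')\in\End(A)\times\End(\Gm^r).
\]
By Eq. \eqref{eq: constants}, $\kappa(N_x)$ is a Galois submodule of $V$, hence is the common kernel of the $\lambda$ which kill it. So (a) holds with $B_x$ the identity component of $\ker(a',a'')$. For (b), take a suitable multiple of $a'$, or of a nonzero row of $a''$.

(c) Suppose $N_x\neq N$. Since $\fn$ is nilpotent, $\fn_x$ has proper image in the constant representation $\fn^{ab}$, and this image is Galois stable. So $\fn_x$ is killed by a simple quotient $Q$ of $\fn^{ab}$, which is also a quotient of $H:=H_1(X_{\ol K},\QQ_p)$. It suffices to see that $H\to Q$ factors through $V$.

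The module $H$ is an extension of $V_pA$ by copies of $\QQ_p(1)$. Thus either $H\to Q$ factors through $V_pA$, or $Q=\QQ_p(1)$. In the second case, let $\mathrm{Div}^0$ be the group of divisors of degree zero supported on $\ol X-X$, and consider
\[
0\ \longrightarrow\ V_pA\ \longrightarrow\ H^1(X_{\ol K},\QQ_p(1))\ \longrightarrow\ \mathrm{Div}^0\otimes\QQ_p\ \longrightarrow\ 0.
\]
The connecting map sends a divisor to the Kummer class of its image in $A(K)$. By Eq. \eqref{eq: kummer}, the Galois invariants of the middle term are $\mathcal U\otimes\QQ_p$. These maps factor through $V$.
\end{proof}

\subsection{Definition and first properties of $\Sigma$}

Let $\Sigma\subset X(\ol K)$ be the complement of the set of $x$ for which
\[
\dim J/B_x\leq 1\qquad\text{and}\qquad N_x=\kappa^{-1}(V_pB_x).
\]
If $x\notin\Sigma$, then Eq. \eqref{eq: conclusion} holds for the map $X\to J/B_x$. So Theorem \ref{thm: fg} will follow once we show that $\Sigma$ is finite.

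The group $N$ acts trivially on the graded pieces of the lower central series of $\fn$. Hence the simple constituents of the $G_x$-module $\fn/\fn_x$ are constant. For $\tau\in\cT$, let $\delta_\tau(x)$ be the total number of their nonzero Hodge--Tate weights over $k_\tau$. As representations of $\Gal(\ol K/K)$, the constituents depend only on the closed point underlying $x$. Thus $\delta_\tau$ takes the same value at all conjugates of $x$.

\begin{lemma}\label{lem: sigma}
Let $x\in\Sigma$. Then:
\begin{itemize}
\item[(a)] $B_x\neq J$.
\item[(b)] Either $\dim\fn/\fn_x\geq3$, or $\dim\fn/\fn_x=2$ and $J/B_x$ is a torus.
\item[(c)] $\delta_\tau(x)\geq2$ for some $\tau\in\cT$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{lem: kummer}(c). There is a surjection $\fn/\fn_x\to V_p(J/B_x)$, and it is not injective if $\dim J/B_x=1$. This gives (b).

At every $\tau$, the module $V_p(J/B_x)$ has $\dim J/B_x$ nonzero Hodge--Tate weights. For (c) it is therefore enough to show that every constituent $Q$ of $\fn$ has a nonzero Hodge--Tate weight at some $\tau\in\cT$. Such a $Q$ is a subquotient of $H^{\otimes n}$ for some $n\geq1$. Its Frobenius weights are thus negative, and $\det Q$ has infinite order. By Katz--Lang \cite{KL}, a character of the fundamental group of a smooth variety over $K_0$ has finite order on the geometric fundamental group. So a power of $\det Q$ is a character $\chi$ of $\Gal(\ol\QQ/K_0)$.

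Suppose that all Hodge--Tate weights of $Q$ at $\cT$ are zero. By hypothesis (iii) and Tate's theorem \cite{Ta}, $\chi$ then has finite order on the inertia groups above $p$. By class field theory $\chi$ has finite order, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{sec: C}

In this section $X$, $k$ and $\LL$ are as in Theorem \ref{thmC}. Let $\mathcal X$ be the smooth projective model of $\ol X$. The Gauss point $\xi$ of the Berkovich space $X^{an}$ is the valuation of $k(X)$ given by the special fiber of $\mathcal X$. The completed residue field of a Berkovich point $y$ is denoted by $\cH(y)$. Put $\Pi=\rho(\pi_1(X))$.

\subsection{The monodromy at the Gauss point}

The following lemma is the only place in this section where unipotence is used.

\begin{lemma}\label{lem: gauss}
The absolute Galois group of $\cH(\xi)$ maps onto $\Pi$.
\end{lemma}

\begin{proof}
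It maps onto $\Gal(\ol k/k)$, so it is enough to treat the geometric parts. The group $\rho(\pi_1(X_{\ol k}))$ is compact and unipotent, hence pro-$p$. Any proper closed subgroup of it lies in a normal subgroup of index $p$. We must therefore show that a connected \'etale $\ZZ/p$-cover $Z\to X_{\ol k}$ cannot split over $\cH(\xi)\otimes_k\ol k$.

Suppose that it does. After enlarging $k$, the cover is given by $y^p=h$, where $h\in k(X)^\times$ is a $p$-th power in $\cH(\xi)$. Multiplying by a $p$-th power from $k(X)$, we may assume that $h$ reduces to $1$ on the special fiber. The divisor of $h$ on $\mathcal X$ is then horizontal and restricts to zero on the special fiber. It has the form $\sum m_iD_i+pD'$, where the $D_i$ are the boundary sections. These are disjoint, so $p$ divides each $m_i$. Thus $Z$ extends to an \'etale cover of $\ol X$.

The normalization of $\mathcal X$ in $k(Z)$ is now \'etale over $\mathcal X$ in codimension one, hence \'etale by purity of the branch locus. It is smooth and proper over $\cO_k$ with geometrically connected generic fiber, so its special fiber is irreducible. This contradicts the existence of $p$ points above $\xi$.
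\end{proof}

\subsection{The Hodge--Tate decomposition in the family}

Choose a connected affinoid neighborhood $Y\subset X^{an}$ of $\xi$ with a toric chart $T$, that is, a map to the circle $|T|=1$ composed of finite \'etale maps and rational embeddings. To find one, take a finite \'etale map $z$ from a Zariski open subset of $X$ onto an open subset $\{g\neq0\}$ of $\mathbb A^1$. For large $n$, let $Y$ be the component containing $\xi$ of
\[
\{\,|p^nz|\leq1,\ |g(z)|\geq|p^n|\,\},
\]
and set $T=1+p^{n+1}z$.

Let $\wt Y\to Y$ be the fiber product of the $\Pi$-torsor defined by $\LL$ with the tower obtained by adjoining $\ol k$ and all $T^{1/p^m}$. It is affinoid perfectoid, and is a torsor under the profinite group
\[
\pi\ :=\ \Pi\times\bigl(\ZZ_p(1)\rtimes\Gal(\ol k/k)\bigr).
\]
Let $\wt\cO$ be its completed ring of functions and $|\wt Y|$ the Berkovich spectrum of $\wt\cO$. Then $Y=|\wt Y|/\pi$, so the projection $|\wt Y|\to Y$ is open.

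We use the following two results.
\begin{itemize}
\item[(1)] (\cite[\S6]{Sc}, \cite[\S2]{LZ}.) The sections over $\wt Y$ of the graded period sheaf $\mathrm{gr}\,\cO\mathbb B_{dR}$ form the ring
\[
\mathbf B=\wt\cO[t^{\pm1},w],\qquad w=t^{-1}\log([T^\flat]/T),
\]
with $t$ of degree $1$ and $w$ of degree $0$. The graded connection, evaluated on $T\,d/dT$, is $\partial=-t^{-1}\partial/\partial w$. An element $\gamma\in\pi$ acts by $\gamma t=\chi_\gamma t$ and $\gamma w=\chi_\gamma^{-1}(w+n_\gamma)$. Here $\chi$ is the cyclotomic character and $n_\gamma\in\ZZ_p$ is the Kummer cocycle of $T$.
\item[(2)] (\cite[Theorem 1.5]{LZ}.) A local system on $X^{an}$ which is de Rham at one classical point is de Rham in the sense of \cite{Sc}. For such a local system, with fiber $W$, let $D(W)$ be the associated graded of the corresponding filtered bundle with connection on $Y$. There is an isomorphism
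\[
\iota:\ D(W)\otimes_{\cO(Y)}\mathbf B\ \xrightarrow{\ \sim\ }\ W\otimes_{\QQ_p}\mathbf B.
\]
It respects the gradings, the graded connections and the action of $\pi$. It is functorial and compatible with tensor operations.
\end{itemize}
Statement (2) applies to all subquotients of tensor constructions on $\LL$.

Put $W_1=\End(L)$ and $W_2=\bigwedge^2W_1$. The bundle $D(W_1)=\End(D(L))$ has two distinguished sections. One is the operator $\Theta$ which multiplies by $i$ in degree $i$. The other is the graded connection evaluated on $T\,d/dT$, an operator $\theta$ of degree $-1$. Since $[\theta,\theta]=0$ and $[\theta,\Theta]=\theta$, we have $\partial\iota(\theta)=0$ and $\partial\iota(\Theta)=\iota(\theta)$. Comparing degrees, we find $\alpha,\beta\in W_1\otimes\wt\cO$ with
\begin{equation}\label{eq: alphabeta}
\iota(\Theta)=\alpha+w\beta,\qquad\iota(\theta)=-t^{-1}\beta,\qquad\iota(\Theta\wedge\theta)=-t^{-1}\alpha\wedge\beta.
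\end{equation}
As $\iota(\Theta)$ is invariant, $\pi$ preserves the $\QQ_p$-span of $\alpha$ and $\beta$.

\begin{lemma}\label{lem: sen}
Let $y\in|\wt Y|$ lie above a classical point $x$, so that $\cH(y)=\CC_p$. There is $c\in\CC_p$ such that
\[
\Theta_x\ :=\ \alpha(y)+c\,\beta(y)
\]
is the operator defining the Hodge--Tate grading of $\LL_x\otimes\CC_p$. It belongs to $\fg_x\otimes\CC_p$, and its rank on $(\fn/\fn_x)\otimes\CC_p$ is the number of nonzero Hodge--Tate weights of $\fn/\fn_x$.
\end{lemma}

\begin{proof}
The stabilizer of $y$ is $\Gal(\ol k/k(x))$, and we use $y$ to identify $\LL_x$ with $L$. By Tate \cite{Ta}, $H^1(k(x),\CC_p(1))=0$. So there is $c$ with $\chi_\gamma\gamma(c)-c=n_\gamma$ for all $\gamma$ in the stabilizer. Evaluation at $y$ together with $w\mapsto c$ is then an equivariant graded homomorphism $\mathbf B\to\CC_p[t^{\pm1}]$. It turns $\iota$ into the Hodge--Tate decomposition of $\LL_x$, which proves the first assertion.

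The Hodge--Tate grading is functorial and compatible with tensor products on the category generated by $\LL_x$. It is therefore given by a cocharacter of $G_x$ over $\CC_p$, with derivative $\Theta_x$. The other assertions follow.
\end{proof}

\subsection{Rational relations near the Gauss point}

For $y\in|\wt Y|$, let $S_1(y)\subset W_1$ and $S_2(y)\subset W_2$ be the smallest $\QQ_p$-subspaces with
\[
\alpha(y),\,\beta(y)\in S_1(y)\otimes\cH(y),\qquad \alpha(y)\wedge\beta(y)\in S_2(y)\otimes\cH(y).
\]
Fix a point $\wt\xi$ above $\xi$.

\begin{prop}\label{prop: hull}
For $i=1,2$, the space $S_i:=S_i(\wt\xi)$ is stable under $\Pi$, and $S_i(y)=S_i$ for all $y$ in a neighborhood of $\wt\xi$.
\end{prop}

\begin{proof}
Write $\Xi_1=\{\alpha,\beta\}$ and $\Xi_2=\{\alpha\wedge\beta\}$. Since $\pi$ preserves the $\QQ_p$-span of $\Xi_i$, the space $S_i$ is stable under the stabilizer of $\wt\xi$. This stabilizer maps onto $\Pi$ by Lemma \ref{lem: gauss}.

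Thus $W_i/S_i$ is a de Rham local system on $X$. Let $e_i$ be the image in $D(W_i/S_i)$ of $\Theta$ if $i=1$, and of $\Theta\wedge\theta$ if $i=2$. By Eq. \eqref{eq: alphabeta} and the definition of $S_i$, the element $\iota(e_i)$ vanishes at $\wt\xi$. Since $\iota$ is an isomorphism, $e_i$ vanishes at $\xi$.

Now $\cO(Y)$ is a domain of dimension one and $\xi$ is not a classical point, so $\cO(Y)\to\cH(\xi)$ is injective. As $e_i$ is a section of a vector bundle, $e_i=0$. Hence
\[
\Xi_i\ \subset\ S_i\otimes\wt\cO,
\]
and $S_i(y)\subset S_i$ for every $y$.

For the opposite inclusion, let $\ell$ range over the unit sphere of the dual of $S_i$, for some norm. The function
\[
(\ell,y)\ \longmapsto\ \max_{v\in\Xi_i}|\ell(v)(y)|
\]
is continuous, and it is positive when $y=\wt\xi$ by the minimality of $S_i$. The sphere is compact, since the field of scalars is $\QQ_p$. So the function is positive for all $\ell$ and all $y$ in a neighborhood of $\wt\xi$. For such $y$, no hyperplane of $S_i$ contains $S_i(y)$.
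\end{proof}

\subsection{Finishing the proof}

Let $\Omega$ be the image in $X^{an}$ of an open neighborhood of $\wt\xi$ on which Proposition \ref{prop: hull} holds for both values of $i$. It is a neighborhood of $\xi$. The complement of $\xi$ in $\ol X^{an}$ is the disjoint union of the open residue classes. By compactness, the complement of $\Omega$ is covered, after a finite extension of $k$, by finitely many closed discs of radius $<1$ in residue discs. So it suffices to show that for a classical point $x\in\Omega$, the operator $\Theta_x$ has rank $\leq1$ on $(\fn/\fn_x)\otimes\CC_p$.

Choose $y$ above $x$ with $S_i(y)=S_i$ for $i=1,2$, and write $\alpha,\beta$ for the values at $y$. We omit extension of scalars to $\CC_p$ from the notation. The spaces $S_i$ are stable under $\fn$, and $\fn/\fn_x$ embeds in $W_1/\fg_x$.

Suppose first that $\beta\in\fg_x$. Then $\alpha\in\fg_x$ by Lemma \ref{lem: sen}. Since $\fg_x$ is defined over $\QQ_p$, we get $S_1\subset\fg_x$. Hence
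\[
[\fn,\Theta_x]\ \subset\ S_1\ \subset\ \fg_x,
\]
and the rank is zero.

Suppose now that $\beta\notin\fg_x$. The element $\alpha\wedge\beta=\Theta_x\wedge\beta$ maps to zero in $\bigwedge^2(W_1/\fg_x)$. Therefore all of $S_2$ maps to zero. For $n\in\fn$, this applies to
\[
n\cdot(\Theta_x\wedge\beta)\ =\ [n,\Theta_x]\wedge\beta+\Theta_x\wedge[n,\beta].
\]
The second term maps to zero because $\Theta_x\in\fg_x$, so the first does too. Thus $[n,\Theta_x]$ is a multiple of $\beta$ modulo $\fg_x$, and the rank is at most one. This proves Theorem \ref{thmC}. \qed

\section{Proof of Theorem \ref{thmB}}\label{sec: B}

We return to the setting of \S\ref{sec: exceptional} and show that $\Sigma$ is finite. This will prove Theorem \ref{thm: fg}, and with it Theorem \ref{thmB}.

\subsection{Boundedness of the degree}

\begin{prop}\label{prop: degree}
There is an integer $d$ such that $[K(x):K]\leq d$ for all $x\in\Sigma$.
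\end{prop}

\begin{proof}
By Lemma \ref{lem: sigma}(c), we may fix $\tau\in\cT$ and consider only those $x\in\Sigma$ with $\delta_\tau(x)\geq2$. Put $k=k_\tau$. The conjugates of $x$ give $[K(x):K]$ distinct points $x'\in X(\ol k)$. Passing from $K$ to $k$ does not change $N$ and can only decrease $N_{x'}$. So Theorem \ref{thmC} shows that all the $x'$ lie in a finite set of closed discs independent of $x$. Let $\mathbb D$ be one of these discs. We enlarge $k$ so that $\mathbb D$ and its center are defined over $k$, and we bound the number of $x'$ in $\mathbb D$.

Consider the differentials on $\ol X_k$ which have at most simple poles along $\ol X-X$, no other poles, and no pole in the residue disc containing $\mathbb D$. Their primitives with coefficients in $k$ form a finite-dimensional $k$-space $\mathcal P$ of analytic functions on $\mathbb D$. By Weierstrass preparation, the number of zeros in $\mathbb D(\ol k)$, counted with multiplicity, is locally constant on the projective space of $\mathcal P$. This space is compact, so the number is bounded. It remains to find a nonzero element of $\mathcal P$ vanishing at all $x'\in\mathbb D$.

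By Lemma \ref{lem: sigma}(a), one of the two cases of Lemma \ref{lem: kummer}(b) occurs. In the first case $a(j_A(x'))=\gamma\in A(K)$ for all $x'$. Choose an invariant differential $\eta$ on $A$ with $(a\circ j_A)^*\eta\neq0$, and let $\log_\eta:A(\ol k)\to\ol k$ be the corresponding logarithm. Then
\[
\log_\eta\circ\,a\circ j_A-\log_\eta(\gamma)
\]
is as required.

In the second case $u(x')=\gamma$ for all $x'$, with $|\gamma|=1$. Since $u(b)=1$ and $b$ is integral, $u$ is invertible on the integral model of $X$. On our residue disc we can thus write $u=z^mu_0$ with $u_0\in\cO_k[[z]]^\times$, where the coordinate $z$ is centered at the boundary point if there is one. If $m\neq0$, then $|u|\neq1$ throughout the disc, and it contains no $x'$. If $m=0$, then $\log u-\log\gamma$ is as required.
\end{proof}

\subsection{A lemma on gonality}

The use of the Castelnuovo--Severi inequality below is standard; compare \cite{Po,CT}.

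\begin{lemma}\label{lem: gonality}
Fix $e\geq1$ and let $m$ be sufficiently large in terms of $e$. Let $Z$ be a smooth projective connected curve over $\ol K$ of gonality $\leq e$, with a faithful action of $\Phi=(\ZZ/p^m)^c$, where $c\in\{2,3\}$. Then $c=2$, and no element of order $p^m$ has a fixed point.
\end{lemma}

\begin{proof}
Let $h$ be a nonconstant function of degree $\leq e$ on $Z$. Its translates under $\Phi$ generate the function field of a curve $Z'$, and $Z\to Z'$ has degree $\leq e$. This field is obtained from $\ol K(h)$ by adjoining at most $\log_2e$ translates. By the Castelnuovo--Severi inequality, each such step takes a field of genus $g$ to one of genus at most $eg+(e-1)^2$. So the genus of $Z'$ is bounded in terms of $e$.

The image $\Phi'$ of $\Phi$ in $\mathrm{Aut}(Z')$ has order at least $p^{mc}/e$ and exponent at most $p^m$. For large $m$, the Hurwitz bound shows that $Z'$ has genus $\leq1$. A finite abelian subgroup of $PGL_2$ is cyclic or has order $4$, so genus $0$ is impossible. In genus $1$, the translations have index $\leq6$ in $\Phi'$. Hence $|\Phi'|\leq6p^{2m}$, which forces $c=2$. Finally, an element with a fixed point on $Z$ has order $\leq6$ on $Z'$, hence order $\leq6e$ on $Z$.
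\end{proof}

\subsection{A tower of bounded gonality}

Suppose that $\Sigma$ is infinite, and choose $x_1,x_2,\ldots\in\Sigma$ over distinct closed points. Let
\[
\Pi=\rho(\pi_1(X)),\qquad\Delta=\rho(\pi_1(X_{\ol K})),
\]
and let $\Pi_n\subset\Pi$ be the Galois image at $x_n$. The group $\Delta$ is compact and Zariski dense in the unipotent group $N$, so it is open in $N(\QQ_p)$. For an open subgroup $U\subset\Delta$, let $X_U$ be the smooth completion of the corresponding cover of $X_{\ol K}$.

Choose a decreasing basis $\Pi(i)$ of open normal subgroups of $\Pi$. After passing to a subsequence, we may assume that:
\begin{itemize}
\item[-] the group $\Lambda_i:=\Pi_n\Pi(i)$ is independent of $n\geq i$;
\item[-] the $\fn_{x_n}$ have the same dimension and converge in the Grassmannian to a subalgebra $\fn_\infty$ of $\fn$.
\end{itemize}

\begin{lemma}\label{lem: tower}
If an open subgroup $U\subset\Delta$ contains $\Delta\cap\exp(\fn_\infty)$, then $X_U$ has gonality $\leq2d$.
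\end{lemma}

\begin{proof}
We use the following consequence of Faltings' theorem on subvarieties of abelian varieties (\cite{Fa,Fr}; see also \cite{CT}). A geometrically connected curve over a finitely generated field of characteristic zero with infinitely many points of degree $\leq d$ has geometric gonality $\leq2d$.

For $n\geq i$, the point $x_n$ lifts with the same residue field to the cover of $X$ defined by $\Lambda_i$. Applying the result just stated to this cover over its field of constants, and using Proposition \ref{prop: degree}, we see that $X_{\Lambda_i\cap\Delta}$ has gonality $\leq2d$. The gonality of a curve is at most that of any cover of it. By compactness, it thus suffices to prove that
\[
\bigcap_i\,(\Lambda_i\cap\Delta)\ \subset\ \exp(\fn_\infty).
\]

An element $h$ of the left side is a limit of elements $g_n\in\Pi_n$. Their images $c_n$ in $\Pi/\Delta$ tend to $1$. The images of the $\Pi_n$ in the compact $p$-adic Lie group $\Pi/\Delta$ have index $\leq d$, so they all contain a fixed open subgroup. Using the logarithm, for large $n$ we can write $c_n=(c_n')^{s_n!}$, where $c_n'$ lies in that subgroup and $s_n\to\infty$. Lift $c'_n$ to $g'_n\in\Pi_n$. Since $\Pi$ is profinite, $(g_n')^{s_n!}\to1$. The elements $g_n(g'_n)^{-s_n!}$ therefore converge to $h$. They lie in $\Pi_n\cap\Delta\subset\exp(\fn_{x_n})$, so $\log h\in\fn_\infty$.
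\end{proof}

\subsection{Finishing the proof}

We choose $c\in\{2,3\}$ and subalgebras
\[
\fn=\fn^0\supset\fn^1\supset\cdots\supset\fn^c\supset\fn_\infty,
\]
with $\fn^{i+1}$ an ideal of codimension one in $\fn^i$ for $i<c$. We put $\Delta_i=\Delta\cap\exp(\fn^i)$ and choose $g_i\in\Delta_i-\Delta_{i+1}$ for $i<c$. There are two cases.

If $\fn_\infty$ has codimension $\geq3$, take $c=3$ and make any choices. This is possible because a maximal subalgebra of a nilpotent Lie algebra is an ideal of codimension one.

Otherwise, by Lemma \ref{lem: sigma}(b), the codimension is $2$ and each $J/B_{x_n}$ is a nontrivial torus. Through $\kappa$, regard the elements of $\mathcal U\otimes\QQ_p$ as homomorphisms $\fn\to\QQ_p(1)$. Each $\fn_{x_n}$ is killed by a nonzero one. By compactness of projective space, $\fn_\infty$ is killed by a nonzero $u_\infty\in\mathcal U\otimes\QQ_p$. The divisor of $u_\infty$ is nonzero at some point of $\ol X-X$. Take $c=2$, $\fn^1=\ker u_\infty$ and $\fn^2=\fn_\infty$, and let $g_0$ generate an inertia group at that point. Then $g_0\notin\Delta_1$, as required.

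Fix $m$. By descending induction we construct open subgroups $U_i\lhd U_i'$ of $\Delta_i$ containing $\Delta_c$, with
\[
U'_i/U_i\ \simeq\ (\ZZ/p^m)^{c-i}.
\]
Start with $U_c=U'_c=\Delta_c$. Given $U_{i+1}$ and $U'_{i+1}$, choose $l$ with $\Pi(l)\cap\Delta_{i+1}\subset U_{i+1}$, and a nontrivial power $h_i$ of $g_i$ lying in $\Pi(l)$. Since $\Delta_{i+1}$ is normal in $\Delta_i$, we have
\[
[\,h_i^{\ZZ_p},\Delta_{i+1}]\ \subset\ \Pi(l)\cap\Delta_{i+1}\ \subset\ U_{i+1}.
\]
Also, $h_i$ has infinite order in $\Delta_i/\Delta_{i+1}\simeq\ZZ_p$. So
\[
U_i'\ :=\ U'_{i+1}\,h_i^{\ZZ_p},\qquad U_i\ :=\ U_{i+1}\,h_i^{p^m\ZZ_p}
\]
are open subgroups of $\Delta_i$, and $U'_i/U_i\simeq(U'_{i+1}/U_{i+1})\times\ZZ/p^m$.

The group $U_0'/U_0\simeq(\ZZ/p^m)^c$ acts faithfully on $X_{U_0}$, which has gonality $\leq2d$ by Lemma \ref{lem: tower}. If $c=2$, the class of $h_0$ has order $p^m$, and it has a fixed point because it comes from an inertia group. For large $m$, both cases contradict Lemma \ref{lem: gonality}. Hence $\Sigma$ is finite.

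Finally, Eq. \eqref{eq: conclusion} shows that $\dim G-\dim G_x=\dim\fn/\fn_x\leq\dim V_pE\leq2$. This gives the last assertion of Theorem \ref{thmB}. \qed

\section{Proof of Theorem \ref{thmA}}\label{sec: A}

\subsection{The choice of a prime}

Fix $b\in X(\CC)$. There is a finitely generated field $K\subset\CC$ over which $X$, its boundary points, $b$ and $\cM$ are defined. For each $p$, the family has a $p$-adic realization $\LL$ on $X_K$, which over $\CC$ is the Betti realization tensored with $\QQ_p$ (see \cite{IM}). In particular its geometric monodromy is unipotent.

The Nori motive $\cM_b$ is a subquotient of a Tate twist of the cohomology of a pair of $K$-varieties. By resolution of singularities, this cohomology is computed by a finite diagram of smooth projective varieties with normal crossings divisors. Spread out this diagram, together with $X$ and $b$, so that they have good reduction over a ring $R_0$ with fraction field $K$. We may take $R_0$ smooth, with nonempty fibers, over $\cO_{K_0}[1/n]$ for some $n$.

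Let $p$ be a prime not dividing $n$. Every embedding $K_0\to\ol\QQ_p$ extends to a homomorphism $R_0\to\cO_k$ for some finite extension $k$ of $\QQ_p$. We can take this homomorphism injective, because by Baire's theorem the $\cO_k$-points of a residue polydisc are not covered by countably many hypersurfaces. Choosing one for each embedding of $K_0$ gives a finite set $\cT$.

The representation $\LL_b$ is unramified over $R=R_0[1/p]$. It is crystalline at each $\tau\in\cT$, by the crystalline comparison theorem for diagrams of normal crossings pairs with good reduction (see \cite{Be}). So Theorem \ref{thm: fg} applies.

\subsection{Passage to motivic Galois groups}

Let $x\in X(\CC)$. The group $G(\cM_x)$ has finite index in the motivic Galois group of the same fiber over $K(x)$ (see \cite{Te} for invariance under extension of algebraically closed fields). The $\QQ_p$-points of the latter group contain the Galois image. So $G(\cM_x)_{\QQ_p}$ contains the identity component of the Zariski closure of that image.

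If $x$ is not algebraic over $K$, the Galois image is all of $\rho(\pi_1(X_K))$. Then $N\subset G(\cM_x)$, and (i) holds.

For all but finitely many of the remaining points, Theorem \ref{thm: fg} gives a dominant morphism $f:X\to E$ with $\dim E\leq1$ satisfying Eq. \eqref{eq: conclusion}. The left side of that equation lies in the connected group $N_x$. Hence $G(\cM_x)$ contains the monodromy of every loop in the kernel of $\pi_1(X(\CC),x)\to\pi_1(E(\CC))$.

Since $G(\cM)=N\cdot G(\cM_x)$, the Malcev Lie algebra of $\pi_1(X(\CC),x)$ maps onto $\fu/\fu_x$. By the previous paragraph, this map factors through a surjection
\[
H_1(E,\QQ)\ \longrightarrow\ \fu/\fu_x.
\]
The Hodge realization of $\cM$ is an admissible variation \cite{Tu}, and its monodromy representation is a morphism of mixed Hodge structures \cite{HZ}. So the surjection above is a morphism of mixed Hodge structures. Since $H_1(E,\QQ)$ is zero or simple, either $\fu_x=\fu$ or the surjection is an isomorphism. This proves Theorem \ref{thmA}. \qed

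\end{document}
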